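\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\wt}{\mathsf m}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{conj}[lem]{Conjecture}

\title{\bf On the relaxation time of the flip walk on triangulations of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the Markov chain on triangulations of the sphere with $n$ vertices that flips a uniform edge at each step. We prove that its relaxation time is at most $n^{7/4+o(1)}$. In particular its mixing time is at most $n^{11/4+o(1)}$, which proves a conjecture of Budzinski.
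\end{abstract}

\section{Introduction}

Random flips have long been used to simulate uniform triangulations of the sphere, and one would like to know how many flips are needed. For $n\geq3$, let $\mathscr T_n$ be the set of rooted type-I triangulations of the sphere with $n$ vertices: loops and multiple edges are allowed, and one oriented edge is distinguished. Flipping an edge $e$ of $t$ replaces it by the other diagonal of the surrounding quadrangle, and we call the result $t^e$. If $e$ has the same face on both sides, then $t^e=t$. When the root is flipped, the new root is oriented uniformly at random. The \emph{flip walk} flips a uniform edge at each step. It is reversible for the uniform measure on $\mathscr T_n$.

Budzinski \cite{Bud} proved that the mixing time of this chain is at least $cn^{5/4}$, and conjectured that it is polynomial. We complement his theorem by upper bounds. The relaxation time is the inverse of the absolute spectral gap \cite{LPW}.

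\begin{thm}\label{main}
The relaxation time of the flip walk on $\mathscr T_n$ is at most $n^{7/4+o(1)}$. Consequently, its mixing time is at most $n^{11/4+o(1)}$. If the initial law has density at most $\exp(n^{o(1)})$ with respect to the uniform measure, then $n^{7/4+o(1)}$ steps suffice to make the total variation distance tend to $0$.
\end{thm}

The last statement covers the initial law of \cite{Bud}, two uniform triangulations glued along a loop, whose density is polynomial. We do not obtain matching upper and lower bounds; see the end of Section \ref{sec:proof}.

The closest earlier work is by Caraceni and Stauffer \cite{CS}. For flips on quadrangulations, they bound the relaxation time by $O(n^{11/2})$ and the mixing time by $O(n^{13/2})$. Caraceni \cite{Car} treats edge rotations on general maps, and the convex polygon is studied in \cite{MT,EF,AFST}. We take from \cite{CS} the idea of comparing flips with moves on labelled trees. Our trees are a continuous version of those of Schaeffer \cite{Sch} and of the slices of Bouttier and Guitter \cite{BG}. They encode the cubic maps with exponential edge lengths of Ambj\o rn and Budd \cite{AB}. Sliding a map along a geodesic appears in the bijections of Bettinelli \cite{Bet}, the cutting and regluing of trees is close to that of Pitman \cite{Pit}, and our martingale decompositions are in the spirit of Lu and Yau \cite{LY}.

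The proof has three stages. We first estimate the cost of regrafting a subtree by flips. The subtree travels a distance $n^{1/4}$ along geodesics, and a rigid displacement by one unit requires about $n^{1/4}$ flips. Moreover, the configurations met on the way are rare, since the subtree sits on a long geodesic. We gain a factor $n^{1/4}$ by letting the labels of the subtree absorb the motion, and releasing them, scale by scale, only at random places. Next, we cut the tree into $n^{\eps}$ pieces and shuffle them. By induction, this gives a Poincar\'e inequality for bounded functions with a stretched exponential error. Finally, we remove the error by revealing the tree one vertex at a time. Vertices of large degree are handled separately in the appendix.

\section{Combinatorial preliminaries and regrafting}

We fix a small $\eps>0$ and set $K=\lfloor n^\eps\rfloor$ and $\lambda=n^{\eps^2}$. The constants $c,C>0$ may change from line to line but do not depend on $\eps$, and $n$ is large in terms of $\eps$. A quantity is \emph{negligible}, and is denoted by $\eta$, if it is at most $\exp(-n^\beta)$ for some $\beta=\beta(\eps)>0$, uniformly in the other parameters. For $f:\mathscr T_n\to\mathbb R$ and $T$ uniform, we write
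\[\cE(f)=\E\sum_e\big(f(T)-f(T^e)\big)^2 .\]

\paragraph{Slices.}
A \emph{zigzag} with $d\geq0$ holes is a sequence $z=(a_0,b_0,\dots,a_d,b_d)$ of positive numbers with $\sum a_i=\sum b_i=:|z|$. We see it as the path of slope $\pm1$ that goes down by $a_0$, up by $b_0$, and so on. Its local minima are its \emph{valleys}, and its $d$ inner peaks are its \emph{holes}. We give it the weight $e^{-|z|}\,da_0\,db_0\cdots da_d$, of total mass $\binom{2d}{d}$. After normalisation, $|z|$ is a Gamma$(2d+1)$ variable, and the two partitions of $[0,|z|]$ are given by $2d$ independent uniform points.

A \emph{slice} $X$ of size $|X|=m$ is a plane tree with $m$ vertices, called its \emph{shape}, in which each vertex carries a zigzag with one hole per child. We call these vertices \emph{faces}. We write $X_v$ for the subslice rooted at $v$, and $\bar v$ for the parent of $v$. Let $\wt$ be the product weight, $\alpha_m$ its mass on slices of size $m$, and $\mu_m$ the corresponding probability measure. The series $y=\sum\alpha_mt^m$ solves $y=t\phi(y)$ with $\phi(y)=(1-4y)^{-1/2}$. Hence the shape is a conditioned critical Galton--Watson tree whose offspring law has exponential tails. By singularity analysis \cite{FS},
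\begin{equation}\label{alpha}
\alpha_m=c\,\rho^{-m}m^{-3/2}\big(1+O(1/m)\big),\qquad \rho=1/(6\sqrt3).
\end{equation}

The \emph{contour} $h$ of $X$ is the zigzag of the root, with the contours of the subslices of its children inserted at the holes. Its values are called \emph{heights}, whereas \emph{depth} refers to the shape. Read cyclically, $h$ codes a plane tree with edge lengths. The leaves of this tree are the peaks and the lowest valley, called the \emph{source}, and its branch points are the other valleys. For each non-root face $v$, glue the two peaks where the contour of $X_v$ starts and ends. We obtain a planar map $M(X)$ with edge lengths. It has two vertices of degree $1$, the source and the initial peak, and all its other vertices have degree $3$.

\begin{lem}\label{encoding}
Under $\mu_n$, the map $M=M(X)$ is uniform among such maps with $n$ faces. Given $M$, the edge lengths are independent exponential variables of mean $1$. Moreover, given $M$:
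\begin{itemize}
\item[(i)] an edge joining two distinct valleys $e^+,e^-$ satisfies $|h(e^+)-h(e^-)|\leq\delta$ with probability at most $6\delta$;
\item[(ii)] some simple path with $k$ edges has length at most $1$ with probability at most $Cn2^k/k!$.
\end{itemize}
\end{lem}

\begin{proof}
The function $h-\min h$ is the distance to the source. Conversely, given a map with generic lengths, cut each edge outside the tree of shortest paths at its farthest point from the source. The duals of the cut edges form a spanning tree of the faces, and the distance to the source draws a zigzag around each face. This inverts the construction.

The length of an uncut edge is a difference of two heights. That of a cut edge is $2H-h(e^+)-h(e^-)$, where $H$ is the height of the corresponding hole. So the Jacobian is always $2^{n-1}$. Since the total length is $\sum|z|$, the first two claims follow.

For (i), suppose that $h(e^+)\geq h(e^-)$, and let $g$ be the last edge of the geodesic from the source to $e^+$. The geodesics to $e^-$ and to the other end of $g$ avoid $g$. Hence the length of $g$ lies in an interval of length $\delta$ determined by the other lengths. There are at most six choices for the higher endpoint and $g$. Claim (ii) is a union bound.
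\end{proof}

Erase the edge ending at the initial peak. Then erase the edge ending at the source, and keep the side of the edge to which it was attached as the root. The dual of the resulting cubic map is some $T(X)\in\mathscr T_n$. Each triangulation comes from exactly $2(3n-4)$ maps, so $T(X)$ is uniform. We write $f(X)$ for $f(T(X))$.

When the length of an edge $e$ joining two valleys passes through $0$, the map $M$ undergoes a flip. For the edge at the source, this means that the source changes side. Let $\Delta_ef$ be the resulting change in $f$. The triangulation is either unchanged or flipped, or its root is reversed or moved to an adjacent edge. We set
\[\Gamma_\delta(X,e)=\delta^{-1}\mathbf 1_{|h(e^+)-h(e^-)|\leq\delta}\,(\Delta_ef)^2 .\]
By Lemma \ref{encoding} and Lemma \ref{root} in the appendix,
\begin{equation}\label{global}
\E\sum_e\Gamma_\delta(X,e)\leq C\cE(f).
\end{equation}

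An \emph{environment} $U$ is what remains of a slice of size $n$ when a subslice, of size $m$ say, is taken out of its hole. We allow $m=n$. Under $\mu_n$, given $U$, the missing subslice has law $\mu_m$. Once $U$ is fixed, we write $f(X)$ for $f(U[X])$, and $\Var_Uf$ for its variance under $\mu_m$. We define
\[\cD_U(f)=\liminf_{\delta\to0}\int\mathbf 1_{\operatorname{depth}(X)\leq2\lambda\sqrt m}\sum_e\Gamma_\delta(U[X],e)\,\mu_m(dX),\]
where the sum is over the edges with an endpoint in $X$. We say that $U$ is \emph{$s$-sparse} if, when its contour is read cyclically from either end of the empty hole, each unit interval of heights contains at most $s$ valleys that are running minima. In the rest of this section, $U$ is $\lambda^2$-sparse and $|f|\leq1$.

\begin{lem}\label{good}
For $m\leq n$, outside an event of negligible $\mu_m$-probability, the slice is \emph{good} in the following sense.
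\begin{itemize}
\item[(G1)] Every zigzag has at most $\lambda$ holes and satisfies $|z|\leq\lambda$. If $m\geq\lambda$, the contour has length at least $m/\lambda$.
\item[(G2)] The depth is at most $\lambda\sqrt m$. For all $k\geq1$, at most $\lambda$ faces of depth $2k$ have descendants at depth $3k$.
\item[(G3)] Heights on faces at distance at most $k$ in the shape differ by at most $\lambda\sqrt k$, for all $k\geq1$. Also $|h(x)-h(x')|\leq\lambda(1+|x-x'|)^{1/4}$ for all $x,x'$.
\item[(G4)] From any point of the contour and in either direction, each unit interval of heights contains at most $\lambda$ valleys that are running minima.
\end{itemize}
\end{lem}

\begin{proof}
Conditioning on the size costs a factor $O(n^{3/2})$, so classical estimates on the unconditioned tree suffice \cite{LG}. Up to negligible events, all degrees are at most $\lambda^{1/8}$. Any $k$ consecutive corners of the shape are within distance $\lambda^{1/4}\sqrt k$ of each other, because increments of the depth are bounded by numbers of ladder times of a centred random walk. Generation $2k$ has at most $\lambda^{1/2}k$ individuals, and each survives $k$ more generations with probability $O(1/k)$. This gives (G2).

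Given the shape, the zigzags are independent. Up to negligible events, they satisfy $|z|\leq\lambda^{1/4}$, and any $k\geq\lambda^{1/2}$ consecutive corners have total length at least $k\lambda^{-1/4}$. The height increments along a branch are symmetric, as one sees by exchanging the $a_i$ and the $b_i$. So Hoeffding's inequality gives (G3). Finally, running minima lie on a geodesic, so (G4) follows from Lemma \ref{encoding}(ii) applied to the slice itself.
\end{proof}

\paragraph{Paths.}
We will deform slices so that the metric map varies continuously and the heights of the valleys are piecewise linear, with speed at most $1$. The map changes only when an edge has length $0$. As the lengths are generic, this happens almost surely for one edge at a time. During the time $\delta/2$ before a flip, the endpoints of the edge have heights within $\delta$. Hence, if a part of a random path contains at most $N$ flips, the Cauchy--Schwarz inequality and Fatou's lemma give
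\begin{equation}\label{cross}
\E\Big(\sum_{\text{flips}}|\Delta f|\Big)^2\leq2N\liminf_{\delta\to0}\E\int\sum_e\Gamma_\delta(X_t,e)\,dt .
\end{equation}
Only edges with a moving endpoint need to be counted.

A \emph{rigid move} translates vertically, by at most $1$, the valleys of $O(\lambda)$ intervals of the contour, and fixes the other valleys. Two valleys joined by an uncut edge are lower than all the valleys on one of the two arcs between them. If one moves and the other does not, each is therefore a running minimum from an end of its own interval. So if the slices involved satisfy (G4) and the moving heights span an interval of length $H$, then
\begin{equation}\label{rigid}
\text{a rigid move produces at most $\lambda^C(H+1)$ flips.}
\end{equation}

\paragraph{Regrafting.}
Let $A,B$ be slices, $x$ a point of the contour of $A$, and $u>0$. Insert at $x$ a \emph{spike}, which goes up by $u$ and down by $u$, and put $B$ in the new hole. This is a bijection onto slices $X$ with a marked non-root face $v$, where $u$ is recovered as the shorter of the two slopes at the hole. It maps $\wt(dA)\,dx\,e^{-u}du\,\wt(dB)$ to $\wt(dX)$. We say that $(A,B)$ is obtained by \emph{cutting} $X$ at $v$. We set
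\[\Pi(dA,dB)=\alpha_m^{-1}\mathbf 1_{|A|+|B|=m}\,\wt(dA)\wt(dB),\]
a symmetric measure of bounded mass.

We write $A\circ_xB$ for the limit $u=0$, where $x$ still counts as a valley. We use three properties of this degenerate configuration.

First, choose $u$ uniformly in $(0,1)$, lengthen the first and last slopes of $B$ by $u$, and insert the result at $x$ with a spike $u$. This \emph{lift} only lengthens one cut edge, so it has the same $\Gamma_\delta$ as $A\circ_xB$. It maps $\Pi(dA,dB)\,dx$ to at most $e^2\mu_m(dX)$ times the counting measure on $v$.

Second, inserting $B$ at the start of $A$ gives the same triangulation as inserting $A$ at the end of $B$. In both cases the two contours are concatenated and the peaks at their ends are glued together.

Third, let $\operatorname{dist}(x,x')=h(x)+h(x')-2\min_{[x,x']}h$ be the distance in the tree coded by the contour of $A$. Points at distance $0$ give the same metric map. So the map varies continuously when the insertion point moves in this tree.

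The next lemma is the key estimate.

\begin{lem}\label{travel}
Given $(A,B)$, let $x,x'$ be random points of the contour of $A$, other than valleys, whose joint law depends only on $A$ and the shape of $B$. Then
\[\int\E\big(f(A\circ_xB)-f(A\circ_{x'}B)\big)^2\,d\Pi\leq K^Cm^{1/4}\cD_U(f)+\eta .\]
\end{lem}

\begin{proof}
We may assume that $A$ and $B$ are good. Put $r_j=K^j$, and let $L\geq0$ be the largest integer with $r_L^4\leq|A|$. Note that $L\leq1/\eps$ and $\lambda^L\leq K$.

\emph{Springs.} For $1\leq j\leq L$, let $k_j=\lceil\lambda^{12}r_j^2\rceil$. By (G2), there are $N_j\geq k_j/(2\lambda)$ consecutive generations between $k_j$ and $2k_j$ in which the faces of $B$ with descendants at depth $3k_j$ form at most $\lambda$ disjoint paths. We call these paths the \emph{springs} of level $j$. Every face deeper than $3k_j$ descends from exactly one of them. Given the shape, the spike lengths along the springs are independent exponential variables, independent of the other coordinates. Changing one of them translates the subslice that it carries.

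To \emph{stretch} a spring by $s\geq0$, take its spikes of length in $(0,1)$ in a uniform random order, and lengthen them by $1$ one after the other until the total added is $s$. For $s<0$, shorten in the same way those of length in $(1,2)$. The orders are chosen once and for all.

Outside a negligible event, the empirical distribution function of the spikes of each spring is within $\lambda N_j^{-1/2}$ of the exponential one. Fix $s=p+\theta\leq\sqrt{N_j}$ with $p\geq0$ an integer and $\theta\in[0,1)$. Let $H_\theta$ be the number of spikes with length in $(\theta,1+\theta)$ after stretching. Summing over the spikes that may have been chosen, we see that the stretched spring has density at most
\[\Big(\frac{eH_1}{H_0}\Big)^p\,\frac{e^\theta H_\theta}{H_0}\leq\exp\big(C\lambda(s+1)N_j^{-1/2}\big)\]
with respect to the original law. The case $s<0$ is identical. Let $B^s$ be obtained by stretching all springs of level $j$ by $s_j$, for each $j$. If $|s_j|\leq C\lambda^2r_j$ for all $j$, then outside the same negligible event,
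\begin{equation}\label{density}
\text{given the shape, the law of $B^s$ is at most twice that of $B$.}
\end{equation}

\emph{The route.} Our state consists of the insertion point, whose height we call $y_0$, and of numbers $y_1,\dots,y_L$. We insert $B^s$ with $s_j=y_j-y_{j-1}$. Thus the part of $B$ between the springs of levels $j$ and $j+1$ lies where it would if $B$ were inserted at height $y_j$.

We define procedures $P_j(x,x')$ that move the insertion point from $x$ to $x'$. They start with $y_0=\dots=y_{j-1}=h(x)$, end with $y_0=\dots=y_{j-1}=h(x')$, and do not change $y_j,\dots,y_L$.
\begin{itemize}
\item $P_1(x,x')$ moves the insertion point at unit speed along the segment from $x$ to $x'$ in the tree. We call this a motion of level $0$.
\item For $P_{j+1}(x,x')$, divide this segment by equally spaced points $p_0=x,\dots,p_k=x'$, where $k=\lceil\operatorname{dist}(x,x')/r_j\rceil$. For $i=1,\dots,k$, choose $w_i$ uniformly in an interval of the contour of length $r_j^4/\lambda$ containing $p_i$. Perform $P_j(p_{i-1},w_i)$, then move $y_j$ at unit speed to $h(p_i)$, then perform $P_j(w_i,p_i)$. We call the middle step a motion of level $j$.
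\end{itemize}
We run $P_{L+1}(x,x')$, which leads from $A\circ_xB$ to $A\circ_{x'}B$.

By (G1) and (G3), the endpoints of each call of $P_j$ are within distance $4\lambda^2r_j$, and the call stays within $5\lambda^2r_j$ of its start. Hence $|s_j|\leq C\lambda^2r_j$ throughout. A call of $P_{j+1}$ makes at most $C\lambda^2K$ calls of $P_j$. So the total time spent at any level is at most $K^Cr_L$.

Now fix a point $z$ of the contour. A call of $P_{j+1}$ makes at most $C\lambda^2$ calls of $P_j$ that start within $10\lambda^2r_j$ of $z$, because the $p_i$ are spaced along a segment. If it makes one, then it starts within $10\lambda^2r_{j+1}$ of $z$. So there are at most $K^C$ such calls of $P_j$ in all. Since the $w_i$ are uniform, the expected time spent at level $j$ with the insertion point in $dz$ is at most $K^Cr_j^{-3}dz$. This also holds for $j=0$.

\emph{The cost.} The route does not depend on the zigzags of $B$. By \eqref{density}, the occupation measure of level $j$ is therefore at most $K^Cr_j^{-3}\,\Pi(dA,dB)\,dx$. For the same reason, we may assume that $B^s$ is good at the start of each of the polynomially many rigid moves that make up the path.

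At a level $j<L$, only the insertion point and faces of $B$ of depth at most $3k_{j+1}$ move. By (G3) and \eqref{rigid}, there are at most $K^Cr_j$ flips per unit of time. This includes the flips that occur when the insertion point passes a vertex, at most $\lambda^C$ per unit of time. So level $j$ contains at most $K^Cr_Lr_j$ flips. At level $L$ the moving heights span at most $\lambda^Cm^{1/4}$, so there are at most $K^Cr_Lm^{1/4}$ flips.

After lifting, a given valley of a given slice can move at level $j$ for at most $K^Cr_j^2$ choices of the marked face $v$. Indeed, either the valley is the insertion point, which leaves two choices, or $v$ is an ancestor of its face. This ancestor is at distance at most $3k_{j+1}$ if $j<L$, and has depth at most $\lambda\sqrt{|A|}+1\leq K^Cr_L^2$ if $j=L$. Also, the lifted slice has depth at most $2\lambda\sqrt m$. By \eqref{cross}, level $j$ contributes at most
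\[K^C\,r_Lr_j\cdot r_j^{-3}\cdot r_j^2\,\cD_U(f)\quad\text{if }j<L,\qquad K^C\,r_Lm^{1/4}\cdot r_L^{-3}\cdot r_L^2\,\cD_U(f)\quad\text{if }j=L.\]
Since $r_L\leq m^{1/4}$, we conclude by summing over $j$ and $L$.
\end{proof}

Cut $X$ at $v$ into $(A,B)$, and let $v'$ be any face. It belongs to one of the two parts. We write $X^{v,v'}$ for the result of inserting the other part, with $u=0$, at the start or at the end of the subslice rooted at $v'$. The choice between start and end is included in the datum $v'$. We also set
\[q(X,v)=\frac1m+\frac{|X_{\bar v}|-|X_v|}{m^{3/2}} .\]

\begin{lem}\label{regraft}
Suppose that the law of $(X,v,v')$ is at most $W\mu_m(dX)\,q(X,v)\,\kappa(v')$, where $\kappa$ is a probability measure depending only on $v$ and the shape of $X$. Then
\[\E\big(f(X)-f(X^{v,v'})\big)^2\leq W\big(K^Cm^{1/4}\cD_U(f)+\eta\big).\]
\end{lem}

\begin{proof}
We may assume that $W=1$, that $A$ and $B$ are good, and that $u\leq\lambda$. First decrease $u$ to $0$. This produces at most $\lambda^Cm^{1/4}$ flips by \eqref{rigid}, and the occupation density of the spike length is at most $e^{-u}$. The sum of $q$ along any branch is at most $2$. So \eqref{cross} bounds the cost by $\lambda^Cm^{1/4}\cD_U(f)$.

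Next, (G1) and (G2) show that the sum of $q$ over all corners of $A$ at which $B$ could be inserted is at most $\lambda^C$. Each corner has length at most $2\lambda$. If $v'\in A$, we can therefore apply Lemma \ref{travel}, at the price of a factor $\lambda^C$.

If $v'\in B$, we move $B$ to the start of $A$ in the same way. We regard the result as $A$ inserted at the end of $B$, and apply Lemma \ref{travel} to the pair $(B,A)$. This is allowed: bounding the length of each corner by $2\lambda$ dominates the law of $v'$ by a measure of mass $\lambda^C$ that depends only on the shapes.
\end{proof}

Lemma \ref{regraft} controls any regluing $X\to X'$ of the two parts of a cut, since both $X$ and $X'$ can be sent to the concatenation of $B$ and $A$. It also controls the two \emph{exchanges}
\begin{equation}\label{exchange}
X=A[R,B]\ \to\ X'=A[B,R],\qquad\qquad X=A[B[R]]\ \to\ X'=B[A[R]],
\end{equation}
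where brackets show the contents of distinguished holes. In $X$, we cut at the root of $R$ and insert $R$ at the start of $B$. In $X'$, we cut at the root of $B$ in the first case, or of $A$ in the second, and insert $B$ at the end of $R$. The two results are the same triangulation.

A \emph{piece} is a slice with some holes left empty. Given $N$ labelled pieces with $N-1$ empty holes in total, an \emph{assembly} is a way of filling the holes with the pieces so as to form one slice.

\begin{lem}\label{assembly}
There are $(N-1)!$ assemblies. If $X$ is a uniform one, then
\[\Var f(X)\leq\sum_{i<N}\E\big(f(X)-f(X_i')\big)^2,\]
where each $X_i'$ is uniform, and is equal to $X$ or obtained from it by an exchange at junctions between pieces. The choice of the exchange does not depend on the lengths.
\end{lem}

\begin{proof}
Let $R$ be the first piece without empty holes, and let $o\neq o'$ be two holes. Take an assembly with $R$ in $o$. If $o$ does not descend from $o'$, exchange the contents of $o$ and $o'$. Otherwise the assembly is $A[B[R]]$ with $B[R]$ in $o'$, and we replace it by $B[A[R]]$. This is a bijection onto the assemblies with $R$ in $o'$. So the hole containing $R$ is uniform, and taking $o'$ uniform bounds the variance of the conditional expectation of $f$ given this hole. We reveal the hole, merge $R$ with the piece that carries it, and iterate.
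\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

The theorem will follow from this Poincar\'e inequality.

\begin{prop}\label{poincare}
For all $f:\mathscr T_n\to\mathbb R$, we have $\Var f\leq K^Cn^{3/4}\cE(f)$.
\end{prop}

We first prove a version with an additive error, by induction on the size of the slice. The next lemma starts the induction.

\begin{lem}\label{base}
If $m\leq K^{20}$, $U$ is $\lambda^2$-sparse and $|f|\leq1$, then $\Var_Uf\leq K^C\cD_U(f)+\eta$.
\end{lem}

\begin{proof}
Label the faces at random and regard each of them as a piece. By Lemmas \ref{assembly} and \ref{regraft}, with $W=m$, the mean conditional variance of $f$ given the labelled zigzags is at most $K^C\cD_U(f)+\eta$.

Given the numbers of holes $d=(d_1,\dots,d_m)$, the zigzags are functions of at most $3m$ independent Gamma or uniform variables. We apply the Efron--Stein inequality. To resample one variable, we fix the assembly and move the variable continuously from its old value to its new one. For good slices, the speeds and the number of flips are at most $K^C$. So is the occupation density, because the laws are log-concave. By \eqref{cross}, the function $F=\E[f\mid d]$ thus satisfies $\E(f-F)^2\leq K^C\cD_U(f)+\eta$.

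For $m\geq2$, the law of $d$ is Dirichlet-multinomial, with $m-1$ balls and all parameters $\frac12$. The P\'olya down-up chain removes a uniform ball and adds it to urn $j$ with probability proportional to $d_j+\frac12$. Its spectral gap is $\frac{m/2}{(m-1)(3m/2-2)}\geq\frac1{3m}$, see \cite[Section 4.1]{KZ}.

Now cut $X$ at a uniform non-root face, choose a uniform point on the union of the two contours, and insert the other part there with an exponential spike. The result $X'$ has law $\mu_m$, and its marked face is uniform. Given $d$, a uniform hole is moved to another face $j$ with probability $(2d_j+1)/(3m-3)$, which is at least half of the down-up probability. Hence
\[\Var F\leq Cm\,\Big(\E(f-F)^2+\E\big(f(X)-f(X')\big)^2\Big),\]
and Lemma \ref{regraft} concludes the proof.
\end{proof}

\begin{lem}\label{weak}
If $m\leq n$, $U$ is $\lambda$-sparse and $|f|\leq1$, then $\Var_Uf\leq K^Cm^{3/4}\cD_U(f)+\eta$.
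\end{lem}

\begin{proof}
Let $m>K^{20}$, and assume only that $U$ is $\lambda^2$-sparse. We write $\mathcal R$ for any quantity bounded by $K^Cm^{3/4}\cD_U(f)+\eta$, and $U_v$ for the environment of $X_v$ in $U[X]$. We will show that
\begin{equation}\label{recursion}
\Var_Uf\leq\mathcal R+\lambda^C\,\E\sum_v\omega(X,v)\Var_{U_v}f,
\end{equation}
where the weights $\omega\geq0$ depend only on $U_v$, vanish unless $|X_v|\leq4\lambda m/K$, and have sum at most $1$ along any branch.

\emph{Step 1: triple points.} Let $\mathcal N$ be the set of slices in which some face has three children whose subslices have size at least $m/K^4$. For $X\in\mathcal N$, cut at the smallest $v$ of three such children, and reinsert $X_v$ at a uniform point of the rest, with an exponential spike. Call the result $X'$, and discard the case where one of the two parts is not good.

The old insertion point lies on one of at most $K^4$ faces with two large children. So the law of $(X',v)$ is at most $(K^5/m)\mu_m(dX')$ for each $v$. As $X'$ has at most $3K^4\lambda\sqrt m$ subslices of size at least $m/K^4$, the law of $X'$ is at most $\frac14\mu_m$. In particular $\mu_m(\mathcal N)\leq\frac13$. Lemma \ref{regraft} applies to both $X$ and $X'$ with $W=K^C\sqrt m$. Hence, for any constant $a\in[-1,1]$,
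\begin{equation}\label{step1}
\E[(f-a)^2;\mathcal N]\leq\mathcal R+\tfrac12\E(f-a)^2 .
\end{equation}

\emph{Step 2: pieces.} Mark $K$ independent uniform faces. The marking is \emph{binary} if no mark is an ancestor of, or equal to, another mark, and no face has three children whose subslices contain marks. In this case $K-1$ faces have two such children. Detaching these children, and leaving their holes empty, gives $K$ \emph{leaves} and $K-1$ \emph{forks}. A leaf is a slice with one mark, and a fork is a piece with two empty holes on a common face. We number the forks from $2$ to $K$ at random.

Let $\P_b$ be the restriction of the probability measure to binary markings. Under $\P_b$, the pieces have product weights, conditioned on their total size, and the assembly is uniform. \emph{Unit} $1$ is leaf $1$, and unit $i\geq2$ consists of leaf $i$ and fork $i$. Let $m_i$ be the size of unit $i$. The generating series of a unit $i\geq2$ is
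\[ty'(t)\cdot\frac{t\phi''(y)}{2(1-t\phi'(y))}=\frac{6y^2}{(1-6y)^2},\]
whose $j$-th coefficient is $c\rho^{-j}(1+O(j^{-1/2}))$.

Put $m_0=m^{1/4}$ and $\bar m=m/K$. Suppose that $X\notin\mathcal N$ is good. Three marks descend from three different children of one face with probability at most $\lambda/K$, since one of these children has size less than $m/K^4$. Some mark is an ancestor of another, or lies in a subslice of size less than $m_0$ attached to an ancestor of another, with probability at most $CK^2\lambda^2m_0/\sqrt m$. So with probability $1-o(1)$, the marking is binary and all leaves have size at least $m_0$.

Let $\nu$ be the law of the units when $(m_i)$ is a uniform composition of $m$ with all parts at least $m_0$ and, given their sizes, the units are independent and follow their weights. Since $Km_0^{-1/2}=o(1)$, the preceding estimates give
\begin{equation}\label{compare}
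c\,(\bar m/m_1)^{1/2}\leq\frac{d\P_b}{d\nu}\leq C(\bar m/m_1)^{1/2}\qquad\text{on }\{\min m_i\geq m_0\}.
\end{equation}
Under $\nu$, outside a negligible event, all $m_i$ are at most $\lambda\bar m$, and at least $cK$ leaves have size at least $\bar m$. Let $\mathcal B$ be the event that the marking is binary, $\min m_i\geq m_0$ and $m_1\geq\bar m$. By symmetry of the marks, $\P(\mathcal B\mid X)\geq c$ for all $X\notin\mathcal N$ outside a negligible set.

Let $F$ be the average of $f$ over all assemblies of the pieces. Given $X$, a face $v$ is the root of a piece with probability at most $K(|X_{\bar v}|-|X_v|)/m\leq K\sqrt m\,q(X,v)$. By Lemmas \ref{assembly} and \ref{regraft},
\begin{equation}\label{shuffle}
\E_b(f-F)^2\leq\mathcal R .
\end{equation}
Taking $a=\nu(F)$ in \eqref{step1} and using \eqref{compare} on $\mathcal B$, we obtain
\begin{equation}\label{step2}
\Var_Uf\leq\mathcal R+C\Var_\nu F .
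\end{equation}

\emph{Step 3: reduction to four units.} Both $F$ and $\nu$ are symmetric in units $2,\dots,K$. Let $V$ be the mean conditional variance of $F$ under $\nu$ given units $5,\dots,K$. By the Efron--Stein inequality, the mean conditional variance of $F$ given the sizes is at most $KV$.

After subtracting $\lceil m_0\rceil-1$ from each part, the sizes are coded by a uniform subset of cardinality $K-1$ in an interval of integers. The Bernoulli--Laplace chain moves a uniform element of this subset to a uniform vacant site, and its spectral gap is at least $1/K$ \cite{DS}. Such a move merges two consecutive parts and splits one. Up to reordering parts $2,\dots,K$, it changes at most three parts. When all parts are at most $\lambda\bar m$, a given merge and a given part to split are chosen with probability at most $C\lambda/K^2$. The same holds for the reverse move.

We compare the conditional mean of $F$ given the sizes, before and after the move, with its conditional mean given the unchanged parts of index at least $2$. By symmetry, the mean squared increment is at most $C\lambda V+\eta$. Therefore
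\begin{equation}\label{step3}
\Var_\nu F\leq C\lambda KV+\eta .
\end{equation}

\emph{Step 4: resampling a subslice.} Let $\mathcal F$ be the event that units $1,\dots,4$ are assembled into a subslice $X_v$. It depends only on the assembly. A uniform binary tree with $K$ leaves has on average at least $cK$ subtrees with four leaves. So $\mathcal F$ has probability $p\geq cK/Q$, where $Q=\binom K4\binom{K-1}3$.

On $\mathcal F$, let $F_v$ be the mean of $f$ over all slices that can fill $U_v$. It depends only on the assembly and on units $5,\dots,K$. By \eqref{compare},
\[V\leq\frac{C\sqrt\lambda}p\Big(\E_b(f-F)^2+\E_b\big[(f-F_v)^2;\ \mathcal F,\ |X_v|\leq4\lambda\bar m\big]\Big)+\eta .\]
Let $\omega(X,v)$ be $\mathbf 1_{|X_v|\leq4\lambda\bar m}$ times the conditional probability that $X_v$ contains exactly four marks and $X_{\bar v}$ contains more. These weights have the announced properties. By symmetry of the labels, the last expectation is at most $Q^{-1}\E\sum_v\omega(X,v)\Var_{U_v}f$. Together with \eqref{shuffle}, \eqref{step2} and \eqref{step3}, this proves \eqref{recursion}.

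\emph{Step 5: induction.} Up to a negligible error, we may keep in \eqref{recursion} only the faces $v$ for which $X\setminus X_v$ has depth at most $\lambda\sqrt m$ and the sparsity constant of $U_v$ exceeds that of $U$ by at most $2\lambda$. For these faces, Fatou's lemma gives $\E\sum_v\omega(X,v)\cD_{U_v}(f)\leq2\cD_U(f)$.

The sizes fall below $K^{20}$ after at most $2/\eps$ iterations. So all the environments remain $\lambda^2$-sparse, the errors remain negligible, and Lemma \ref{base} applies at the end. The coefficient $\tau(m)$ of $\cD_U(f)$ satisfies
\[\tau(m)\leq K^Cm^{3/4}+\lambda^C\max_{m'\leq4\lambda m/K}\tau(m').\]
For small $\eps$ we have $\lambda^C(4\lambda/K)^{3/4}\leq\frac12$, and the lemma follows.
\end{proof}

We now turn to unbounded functions. Choose $\beta\leq\eps^2$ such that all the errors so far are at most $\exp(-n^\beta)$, and set $D=n^{\beta/2}$. For a face $v$, let $Z_v$ record the sizes of the subslices of its children, and the slopes $a_0,b_0,\dots,a_d$ of its zigzag rounded down to multiples of $n^{-10}$. We say that $Z_v$ is \emph{large} if $d$ or the sum of the rounded $a_i$ exceeds $D$. Under $\mu_m$, every possible value of $Z=Z_{\mathrm{root}}$ that is not large has probability at least $n^{-CD}$.

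\begin{lem}\label{onestep}
If $U$ is $\lambda$-sparse, then for all $f$,
\[\Var_U\big(\E[f\mid Z]\big)\leq K^Cm^{1/4}\cD_U(f)+2\mu_m(f^2;Z\text{ large})+n^{-2}\mu_m(f^2).\]
\end{lem}

\begin{proof}
Normalise so that $\mu_m(f^2)=1$. The large values contribute at most $2\mu_m(f^2;Z\text{ large})+2\mu_m(Z\text{ large})$, and the last probability is negligible. The other values contribute $\Cov(f,g)^2$, for some function $g$ of $Z$ that vanishes on large values and has $\E g^2\leq1$. In particular $|g|\leq n^{CD}$.

Truncating $f$ at $\pm\Theta$, with $\Theta=\exp(D\log^2n)$, changes the covariance by at most $2n^{CD}/\Theta$ and does not increase $\cD_U(f)$. So we may assume $|f|\leq\Theta$. The errors in the previous lemmas are then multiplied by $\Theta^2$, and stay negligible. If $m=1$, we conclude by Lemma \ref{weak}.

Let $m\geq2$. A \emph{collar} is a piece with a single empty hole, located on its root face. Write $X=Y[X']$, where $X'$ is the first largest subslice attached to the root, and let $j=|Y|$. When $g\neq0$, we have $m-j\geq m/(2D)$. We can write $g=\gamma(Y)$, where $\gamma$ vanishes on the collars that cannot arise in this way.

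Choose a uniform face of $X'$ and insert $Y$ between this face and its parent. Call the result $X^*$; it equals $X$ if the root of $X'$ is chosen. This is an exchange as in \eqref{exchange}, and on $\{g\neq0\}$, Lemma \ref{regraft} applies at both ends with $W=\lambda^C$. Hence
\[\E\big[g\,(f(X)-f(X^*))\big]^2\leq K^Cm^{1/4}\cD_U(f)+\eta .\]
On the other hand, $\E[g\,f(X^*)]=\mu_m(fG)$ and $\E g=\mu_m(G)$, where
\[G(X)=\sum_{v}\ \sum_{v'\text{ child of }v}\frac{\gamma(X_v\setminus X_{v'})}{m-|X_v\setminus X_{v'}|}.\]
We have $\Cov(f,G)^2\leq\Var_Uf\cdot\Var G$. By Lemma \ref{weak}, it remains to show that $\Var G\leq\lambda^Cm^{-1/2}$. It suffices to prove this for each dyadic part $G_J$, in which the size of the collar is restricted to $[J,2J)$.

Expand $G_J^2$ as a sum over pairs of collars. Two collars overlap only if the root of one lies in the other. In a good slice, a given collar therefore overlaps at most $C\lambda^2\sqrt m$ others of the same class. The diagonal terms have total expectation at most $2D/m$. By the inequality $2|ab|\leq a^2+b^2$, the overlapping pairs contribute at most $\lambda^Cm^{-1/2}$.

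Removing two disjoint collars of sizes $j,j'$ leaves a slice of size $k=m-j-j'$, into which they can be inserted in $k(k+1)$ ways. So the ratio between their weights in $\E[G_J^2]$ and in $\E[G_J]^2$ is
\[\frac{k(k+1)\,\alpha_k\,\alpha_m}{(m-j)(m-j')\,\alpha_{m-j}\,\alpha_{m-j'}}=1+O(J/m)\]
by \eqref{alpha}, where the ratio is $0$ if $k\leq0$. Collars have generating series $t\phi'(y)$, so $\P(|Y|=j,\,g\neq0)\leq CD^{3/2}j^{-3/2}$. The disjoint pairs thus exceed $\E[G_J]^2$ by at most
\[C\frac Jm\,\E\big[|g|;|Y|\geq J\big]^2\leq CD^{3/2}\frac{\sqrt J}m\leq\lambda^Cm^{-1/2}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{poincare}]
Let $f$ be centred, let $X$ have law $\mu_n$, and put $\bar f=\E[f\mid(Z_v)_v]$. The heights of two slices with the same variables $Z_v$ differ by at most $Cn^{-9}$. By Lemma \ref{encoding}(i), given $T(X)$, all such slices have the same map as $X$ except with probability $Cn^{-8}$. Hence $\E(f-\bar f)^2\leq Cn^{-8}\E f^2$.

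Reveal the $Z_v$ in depth-first order. Given the past, $Z_v$ is independent of the environment $U_v$. By orthogonality of martingale increments and Jensen's inequality,
\[\Var\bar f\leq\E\sum_v\Var_{U_v}\big(\E[f\mid U_v,Z_v]\big).\]
By Lemma \ref{encoding}(ii), given $T(X)$, all the $U_v$ are $\lambda$-sparse outside a negligible event. So the other environments contribute at most $\eta\,\E f^2$. To the sparse ones we apply Lemma \ref{onestep}.

A valley belongs to at most $2\lambda\sqrt n+1$ subslices of depth at most $2\lambda\sqrt n$. By Fatou's lemma and \eqref{global},
\[\E\sum_v|X_v|^{1/4}\,\cD_{U_v}(f)\leq C\lambda n^{3/4}\cE(f).\]
The faces of $X$ are the vertices of $T(X)$. Given $T(X)$, a vertex of degree less than $D/10$ has a large $Z_v$ with negligible probability. By Lemma \ref{degrees} in the appendix, the large values therefore contribute at most $\lambda^C\cE(f)+n^{-1}\E f^2$. Altogether $\E f^2\leq K^Cn^{3/4}\cE(f)+\frac12\E f^2$.
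\end{proof}

We can now prove Theorem \ref{main}. The Dirichlet form of the flip walk is $\cE(f)/(6n-12)$. By Proposition \ref{poincare}, its spectral gap is at least $n^{-7/4-C\eps}$ for every small $\eps$ and all large $n$. By Lemma \ref{root}, its smallest eigenvalue is at least $-1+c/n$. This gives the bound on the relaxation time $t_{\mathrm{rel}}$. From an initial law of density at most $e^H$, the total variation distance after $k$ steps is at most $\exp(H/2-k/t_{\mathrm{rel}})$. Since $\log\#\mathscr T_n=O(n)$, the other two statements follow. \qed

\medskip
We close with two remarks on what is lost in the proof, and a question.

\begin{rem}
The exponent $7/4$ is $1+\frac12+\frac14$. The term $\frac12$ comes from the depth of the tree. The term $\frac14$ comes from Lemma \ref{regraft}, where the flips are concentrated near a single geodesic. If the factor $m^{1/4}$ could be removed from that lemma, Section \ref{sec:proof} would give a relaxation time of at most $n^{3/2+o(1)}$. We have not been able to do this.
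\end{rem}

\begin{rem}
The additional factor $n$ in the mixing time comes only from the size of the state space. Our argument does not give a logarithmic Sobolev inequality, because Lemma \ref{onestep} relies on averaging over the unexplored part of the tree, which is then typical.
\end{rem}

\begin{conj}
The mixing time of the flip walk is at most $n^{3/2+o(1)}$.
\end{conj}

\appendix
\section{Large degrees and motion of the root}

This appendix contains the two facts about flips that were used above. We write $d_v$ for the degree of a vertex $v$ of the uniform triangulation $T$.

\begin{lem}\label{degrees}
For every $p\geq1$ there is $C_p$ such that, for all $j\geq1$ and all $f$,
\[\psi_j:=\E\Big[f^2\sum_vd_v\mathbf 1_{d_v\geq j}\Big]\leq C_p\big(j^2\cE(f)+j^{-p}n\,\E f^2\big).\]
\end{lem}

\begin{proof}
Let $N_j$ be the number of vertices of degree at least $j$. For $k\leq j$, let $e(j,k)$ be the number of edges joining a vertex of degree at least $j$ to one of degree less than $k$. All thresholds below are at least $100$.

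\emph{Drift of the degrees.} Let $\pi_v$ be the number of neighbours of $v$ of degree $1$. A flip removes the two ends of an edge and adds an end in each of the two opposite corners. At $v$, there are as many ends as corners. Correcting for the edges that cannot be flipped, we get
\[\sum_e\big(d_v(T^e)-d_v(T)\big)=\mathbf 1_{d_v=1}-\pi_v .\]
Let $\Phi=\sum_v\varphi(d_v)$, where $\varphi'$ is $0$ below $j/2$, is $1$ above $j$, and is linear in between. At most $2d_v$ flips change $d_v$, each by at most $2$. By Taylor's formula,
\[\sum_{d_v\geq j}\pi_v\leq-\sum_e\big(\Phi(T^e)-\Phi(T)\big)+CN_{j/4}.\]
Multiply by $f^2$ and take expectations. By reversibility and the Cauchy--Schwarz inequality, the first term on the right gives at most $C\sqrt{\cE(f)\psi_{j/4}}$. Hence
\begin{equation}\label{pendant}
\E\Big[f^2\sum_{d_v\geq j}\pi_v\Big]\leq C\big(\psi_{j/4}/j+j\cE(f)\big).
\end{equation}

\emph{Emptying a neighbour.} Mark an edge from $v$ to $u$, with $d_v\geq j$ and $d_u<k$. Let $w$ be the third vertex of the triangle on its left. As long as $d_u>1$, flip the side $uw$ of this triangle. This is always possible. It does not decrease $d_v$, and it decreases $d_u-\mathbf 1_{w=u}$ by exactly $1$. So $d_u=1$ after fewer than $k$ flips. Each step is injective on triangulations with a marked oriented edge, if we fix a rule for orienting a flipped root. Together with \eqref{pendant}, this gives
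\begin{equation}\label{neighbour}
\E[f^2e(j,k)]\leq2k\,\E\Big[f^2\sum_{d_v\geq j}\pi_v\Big]+Ck^2\cE(f)\leq C\Big(\frac kj\,\psi_{j/4}+j^2\cE(f)\Big).
\end{equation}

\emph{Planarity.} Consider the graph induced by the vertices of degree at least $k$. By Euler's formula, it has at most $2N_k+F_1$ triangular faces, where $F_1$ counts its faces of degree $1$. Such a face is bounded by a loop, and contains a neighbour of the base of this loop. These neighbours are distinct, so $F_1\leq N_{k'}+e(k,k')$ for any $k'\leq k$. A corner at a vertex of degree at least $j$ either lies in one of these triangular faces, or is adjacent to an edge counted by $e(j,k)$. Therefore
\[\sum_vd_v\mathbf 1_{d_v\geq j}\leq2e(j,k)+3e(k,k')+9N_{k'}.\]
With $k=j/c_1$ and $k'=k/c_2$, inequality \eqref{neighbour} yields
\[\psi_j\leq C\Big(\frac{\psi_{j/4}}{c_1}+\frac{\psi_{j/(4c_1)}}{c_2}+\frac{c_1c_2}j\,\psi_{j/(c_1c_2)}+j^2\cE(f)\Big).\]
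Choose $c_1$, then $c_2$, then $j_0$ so large that $C\big(4^p/c_1+(4c_1)^p/c_2+(c_1c_2)^{p+1}/j_0\big)\leq\frac12$. For $j\leq j_0$ we have $\psi_j\leq6n\,\E f^2$, and the lemma follows by induction.
\end{proof}

\begin{lem}\label{root}
Let $n$ be large. The expected sum of the squared changes of $f$, when the root is reversed or moved to an edge of an adjacent triangle, is at most $C\cE(f)$. Moreover, all eigenvalues of the flip walk are at least $-1+c/n$.
\end{lem}

\begin{proof}
We work in the dual cubic map. Two non-loop edges with exactly one common endpoint correspond to the diagonals of a pentagon, and five flips exchange them. Two parallel edges can be exchanged through the third edge at one of their endpoints. A non-loop root can be reversed by flipping it twice. If the old or the new root is a loop, we first flip the edge that attaches this loop, and we undo this flip at the end.

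So each of these moves of the root is a sequence of boundedly many flips, all within bounded dual distance of the root. Each transition of the chain is used by boundedly many such sequences, which proves the first claim.

Near the root there is also a pentagon whose diagonals are different from the root. Its five flips give a closed walk $t=t_0,\dots,t_5=t$, so that $4f(t)^2\leq5\sum_{i<5}(f(t_i)+f(t_{i+1}))^2$. Again each transition is used boundedly many times. Summing over $t$ gives $\langle f,(I+P)f\rangle\geq(c/n)\langle f,f\rangle$, where $P$ is the transition matrix.
\end{proof}

\end{document}
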